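# Binary rank can be quasi-polynomially larger than nonnegative rank

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct 0/1 matrices of nonnegative rank at most $r$ whose nonnegative integer rank (binary rank) is $\exp(\log^{2-o(1)} r)$. The exponent 2 is optimal. This answers a question of Watson, who obtained a gap of a factor $4/3$. We also construct normal affine semigroups whose cone is the orthant $\mathbb R_+^n$ and whose slack matrix has entries at most $n^2$, but all of whose lifts, in the sense of Gouveia and Wiebe, have size $2^{n^{\Omega(1)}}$.

## 1. Introduction

Let $M$ be a nonnegative integer matrix. Its *nonnegative rank* $\operatorname{rk}_+(M)$ is the least $r$ such that $M$ is a sum of $r$ products $uv^\top$ of nonnegative real vectors. Its *nonnegative integer rank* $\operatorname{rk}_{\mathbb N}(M)$ is defined in the same way with nonnegative integer vectors. Logarithms are in base 2.

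Yannakakis [Y] showed that $\operatorname{rk}_+$ measures the size of polyhedral lifts. Gouveia and Wiebe [GW1] showed that $\operatorname{rk}_{\mathbb N}$ measures the size of lifts of affine semigroups. They asked how far apart the two ranks can be, and proved that the gap is unbounded for rank-two matrices of Fibonacci numbers. If $\Delta$ is the largest entry, their lower bound is $\Omega(\log\log\Delta)$. They also note the lack of lower-bound methods specific to $\operatorname{rk}_{\mathbb N}$ [GW1, GW2].

The central case is that of 0/1 matrices, where large entries cannot cause a gap. Here $\operatorname{rk}_{\mathbb N}(M)$ is the least number of all-one rectangles that partition the ones of $M$. It is called the *binary rank* or *biclique partition number*, and its logarithm is the unambiguous communication complexity. A theorem of Lovász and Saks [LS] implies
$$\log \operatorname{rk}_{\mathbb N}(M)=O\big(\log^2\operatorname{rk}_+(M)\big)\qquad\text{for every 0/1 matrix }M. \tag{1}$$

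To my knowledge, the best previous separation is Watson's [W]: a family with $\operatorname{rk}_{\mathbb N}=\frac43\operatorname{rk}_+$. He also obtained an exponential gap for *partial* matrices, to which (1) does not apply. He asked for the best separation between the two logarithms for total matrices, which was known only to be "at least an additive constant and at most quadratic". Later work has studied Kronecker powers of small examples (see [Kr]), which can give at most a polynomial gap between the ranks.

We show that the quadratic bound is the truth, up to $\log\log$ factors.

**Theorem 1.** There is $c>0$ such that for every sufficiently large $r$ there is a 0/1 matrix $M$ with
$$\operatorname{rk}_+(M)\le r\qquad\text{and}\qquad \log\operatorname{rk}_{\mathbb N}(M)\ge \frac{c\,\log^2 r}{(\log\log r)^5}.$$
Moreover, the complementary 0/1 matrix has binary rank at most $r$.

Our second result separates discrete lifts from convex lifts exponentially, with small entries. The definitions are recalled in Section 6.

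**Theorem 2.** There is $c>0$ such that for infinitely many $n$ there is a normal affine semigroup $\Gamma$ with the following properties. Its cone is $\mathbb R^n_+$, its slack matrix has nonnegative rank $n$ and entries at most $n^2$, and every lift of $\Gamma$ has size at least $2^{n^c}$.

**Idea of the proof of Theorem 1.** A nonnegative factorization can average over the random seeds of an algorithm, but it cannot tolerate any error. We start from a function that has a fast randomized algorithm but an input with no short certificate (Section 4).

We then add an input $u$ that declares some seeds *active*. The active seeds always have total weight exactly 1, yet finding one is deterministically hard (Section 3). We change the function so that every active seed gives the right answer. This yields an exact small factorization over the reals.

A small integer factorization would give a deterministic algorithm that finds short certificates (Section 2). That algorithm cannot find an active seed, so it would have to certify the original function, which is impossible (Section 5).

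The only external result used in the proof of Theorem 1 is Bonami's inequality.

## 2. A lower-bound method for binary rank

Let $N$ be sufficiently large, and let $\Sigma=\{\pm1\}^b$ with $2\le|\Sigma|\le N$. Put
$$m=N^{20},\qquad p=N^4,\qquad \mathcal X=[m]^N,\qquad \mathcal Y=\Sigma^{[N]\times[m]}.$$
For $x\in\mathcal X$ and $y\in\mathcal Y$, let $y[x]=(y(i,x_i))_{i\in[N]}\in\Sigma^N$. To a function $f$ on $\Sigma^N$ we associate the matrix
$$M_f(x,y)=f(y[x]).$$

If $f$ is 0/1-valued and has a decision tree of depth $D$, then
$$\operatorname{rk}_{\mathbb N}(M_f)\le(m|\Sigma|)^D. \tag{2}$$
Indeed, an accepting leaf together with the values $x_i$ at its queried coordinates defines a rectangle, and these rectangles partition the ones.

A *certificate* for an input $z\in f^{-1}(1)$ is a set $I\subseteq[N]$ such that $f(z')=1$ whenever $z'_I=z_I$.

**Theorem 3.** Let $f:\Sigma^N\to\{0,1\}$, let $1\le d\le N^{2/3}$, and put $w=2(d+1)/\log m$.

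(a) If the ones of $M_f$ can be covered by at most $2^d$ all-one rectangles, then every $z\in f^{-1}(1)$ has a certificate of size at most $w$.

(b) If $\operatorname{rk}_{\mathbb N}(M_f)\le2^d$, then some decision tree of depth $O(d^2)$ outputs, on every $z\in f^{-1}(1)$, a certificate for $z$ of size at most $w$.

We also apply (2) and Theorem 3 when some variables have domains smaller than $\Sigma$. For each such variable, fix a surjection from $\Sigma$ onto its domain. This changes neither decision-tree depths nor certificates.

Part (a) is a version of the nondeterministic lifting theorem of [GLMWZ]. Part (b) is the one that distinguishes the two ranks. Its proof combines Yannakakis's protocol, which Watson used for partial matrices, with the rectangle decompositions of [GPW, GGKS] and a simulation in the style of [RM, LMMPZ].

### Three lemmas

Densities are taken relative to $\mathcal X$ or $\mathcal Y$, and $\Pr_{x\in X}$ refers to the uniform distribution on $X$.

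**Lemma 4.** Let $J\subseteq[N]$. Let $X\subseteq\mathcal X$ be nonempty, with $\Pr_{x\in X}[x_H=\alpha]\le2m^{-|H|/2}$ for all $H\subseteq J$ and $\alpha\in[m]^H$. Let $\gamma:X\to\Sigma^J$ be arbitrary. Then the set of $y$ for which no $x\in X$ satisfies $y[x]_J=\gamma(x)$ has density at most $2^{-p}$.

*Proof.* Bonami's inequality [O, Theorem 9.21] states that a polynomial $\phi$ of degree at most $t$ in independent uniform signs satisfies $\|\phi\|_p\le(p-1)^{t/2}\|\phi\|_2$ for $p\ge2$.

Let $y$ be uniform, and put $Z(y)=|\Sigma|^{|J|}\Pr_{x\in X}[y[x]_J=\gamma(x)]$. Expanding in the characters of the group $\Sigma^J$ gives
$$Z=\sum_\chi\phi_\chi,\qquad \phi_\chi(y)=\mathbb E_{x\in X}\big[\chi(\gamma(x))\,\chi(y[x]_J)\big].$$
The trivial character contributes 1. If $\chi=(\chi_i)$ is nontrivial exactly on the coordinates in $H$, then
$$\phi_\chi(y)=\sum_{\alpha\in[m]^H}c_\alpha\prod_{i\in H}\chi_i(y(i,\alpha_i)),\qquad |c_\alpha|\le\Pr_{x\in X}[x_H=\alpha].$$
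The signs $\chi_i(y(i,a))$, for $i\in H$ and $a\in[m]$, are independent and uniform. Hence $\|\phi_\chi\|_2^2=\sum c_\alpha^2\le2m^{-|H|/2}$, and so $\|\phi_\chi\|_p\le\sqrt2\,N^{-3|H|}$.

At most $N^{|H|}$ characters correspond to a given $H$. Therefore
$$\|Z-1\|_p\le\sqrt2\big((1+N^{-2})^N-1\big)\le\tfrac12 .$$
Markov's inequality gives $\Pr[Z=0]\le2^{-p}$. ∎

Call a nonempty $X\subseteq\mathcal X$ *$I$-structured* if $x_I$ is constant on $X$ and $\Pr_{x\in X}[x_H=\alpha]\le m^{-|H|/2}$ for all $H\subseteq[N]\setminus I$ and all $\alpha$. Such a set has density at most $m^{-|I|}$. Every set of density at least $1/2$ is $\emptyset$-structured.

**Lemma 5.**

(i) If $X\neq\emptyset$ and $x_I$ is constant on $X$, then for some $I'\supseteq I$ there is an $I'$-structured $X'\subseteq X$ with $|X'|\ge m^{-|I'\setminus I|/2}|X|$.

(ii) Let $z\in\Sigma^N$. Suppose that $X$ is $I$-structured, that $Y$ has density greater than $2^{-p}$, and that $y[x]_I=z_I$ throughout $X\times Y$. Then $y[x]=z$ for some $(x,y)\in X\times Y$.

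*Proof.* For (i), choose a maximal $H\subseteq[N]\setminus I$ such that some fibre $X'=\{x\in X:x_H=\alpha\}$ has size at least $m^{-|H|/2}|X|$. The empty set qualifies, so $H$ exists. By maximality, $X'$ is $(I\cup H)$-structured.

For (ii), apply Lemma 4 with $J=[N]\setminus I$ and $\gamma\equiv z_J$. ∎

In a communication protocol, Alice holds $x$ and Bob holds $y$. The output is determined by the transcript.

**Lemma 6.** Let $X_0$ and $Y_0$ have density at least $1/2$. Let $\Pi$ be a deterministic protocol on $X_0\times Y_0$ that uses at most $C\le N^2$ bits. Then there is a decision tree of depth at most $C$ which, on every $z\in\Sigma^N$, outputs $\Pi(x,y)$ for some $(x,y)\in X_0\times Y_0$ with $y[x]=z$.

*Proof.* We build a transcript one bit at a time. After $t$ bits, we have queried a set $I$ of coordinates and hold a rectangle $X\times Y\subseteq X_0\times Y_0$ consistent with the transcript. We maintain these invariants:

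- $X$ is $I$-structured and has density at least $\frac12\,4^{-t}m^{-|I|/2}$;
- $Y$ has density at least $\frac12(4m^N)^{-t}$, which exceeds $8\cdot2^{-p}$ for $t\le N^2$;
- $y[x]_I=z_I$ throughout $X\times Y$.

They hold initially with $I=\emptyset$. One step has three parts.

First, if Bob speaks next, choose his more frequent bit and restrict $Y$ accordingly.

Second, put $J=[N]\setminus I$. Call $x\in X$ *poor* if there is $\gamma(x)\in\Sigma^J$ such that fewer than $|Y|/(2m^N)$ elements $y\in Y$ satisfy $y[x]_J=\gamma(x)$. Taken over all poor $x$, these elements make up less than half of $Y$. If at least half of $X$ were poor, the set of poor rows would satisfy the hypothesis of Lemma 4 and violate its conclusion. So we can delete the poor rows and keep at least half of $X$. If Alice speaks next, now choose her more frequent bit and restrict $X$ accordingly.

Third, apply Lemma 5(i) to get $X'$ and $I'$, and query $z$ on $I'\setminus I$. Keep those $y\in Y$ with $y[x]_{I'}=z_{I'}$. This condition does not depend on the choice of $x\in X'$. Since $x$ is not poor, at least a $1/(2m^N)$ fraction of $Y$ is kept. The invariants now hold for $t+1$.

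When the transcript is complete, we return its output. Lemma 5(ii) supplies the required pair $(x,y)$. The first invariant gives $\frac12 4^{-t}m^{-|I|/2}\le m^{-|I|}$. Hence $|I|\le\lfloor(4C+2)/\log m\rfloor\le C$. ∎

### Proof of Theorem 3

Fix a cover of the ones by at most $2^d$ all-one rectangles. In case (b), take it to be a partition. Process each rectangle $R=A\times B$ separately, as follows.

As long as the remaining part of $A$ has density at least $2^{-d-1}$, remove from it a structured *piece* using Lemma 5(i). An $I$-structured piece obtained in this way has density at least $2^{-d-1}m^{-|I|/2}$ and at most $m^{-|I|}$. Hence $|I|\le w$. Mark the rows left over at the end.

For each $I$-structured piece $A'$, partition $B$ into classes according to the value of $y[x]_I$, where $x\in A'$. Mark the columns in every class of density at most $2^{-p}$.

Let $X_0$ and $Y_0$ be the rows and columns that were never marked. The marked rows have density at most $1/2$. The marked columns have density at most $2^dm^NN^N2^{-p}\le1/2$.

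Suppose $(x,y)\in R\cap(X_0\times Y_0)$. Then $x$ lies in an $I$-structured piece $A'$ of $R$, and the class $B'$ of $y$ has density greater than $2^{-p}$. By Lemma 5(ii), every input that agrees with $y[x]$ on $I$ equals $y'[x']$ for some $(x',y')\in A'\times B'\subseteq R$. Thus $I$ is a certificate for $y[x]$ of size at most $w$. Note that $I$ depends only on $R$ and $x$.

By Lemma 5(ii), every $z$ equals $y[x]$ for some $(x,y)\in X_0\times Y_0$. This proves (a).

For (b), the players first find the rectangle containing $(x,y)$, or learn that there is none, by Yannakakis's protocol. They keep a list of candidate rectangles. Since the rectangles are disjoint, each candidate is row-disjoint from at least half of the others, or column-disjoint from at least half of them.

Alice names a candidate of the first kind whose rows include $x$. If she cannot, Bob names one of the second kind whose columns include $y$. If neither can, no candidate contains $(x,y)$. Otherwise, the other player says whether the named rectangle contains $(x,y)$. If it does not, they discard it together with at least half of the other candidates. The total cost is $O(d^2)$ bits.

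Once $R$ is known, Alice announces $I$, using $O(w\log N+1)=O(d)$ bits. The whole protocol uses $O(d^2)\le N^2$ bits. Lemma 6 turns it into the required decision tree. ∎

## 3. A partition of unity that is hard to search

**Proposition 7.** For every integer $s\ge1$ there are $\nu=\Theta(s^{10})$, $n=\Theta(s^{90})$, functions $T_1,\dots,T_n:\{\pm1\}^\nu\to\{0,1\}$ each depending on at most 64 variables, and weights $\lambda_i\ge0$, such that:

(i) $\sum_i\lambda_iT_i(u)=1$ for every $u$.

(ii) An adversary can answer any $s$ or fewer adaptive queries to $u$ so that the following holds afterwards. For every $K\subseteq[n]$ with $|K|\le s$, some $u$ consistent with the answers has $T_i(u)=0$ for all $i\in K$.

*Proof.* **A low-degree function that is hard to fix.** As in [OSTWZ], we iterate the function
$$\psi_1(a,b,c,d)=\tfrac12(ac+ad+bc-bd),$$
which maps $\{\pm1\}^4$ to $\{\pm1\}$. It remains nonconstant when any two variables are fixed. Indeed, fixing $a,b$ or fixing $c,d$ leaves plus or minus a variable, and fixing any other pair leaves a quadratic monomial.

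Let $\psi_{j+1}$ be $\psi_1$ applied to four copies of $\psi_j$ on disjoint variables. If fewer than $3^{j+1}$ variables are fixed, then at most two copies have $3^j$ or more fixed variables. By induction, one must fix at least $3^j$ variables to make $\psi_j$ constant.

Thus $\psi=\psi_3$ has 64 variables and degree at most 8, and it cannot be made constant by fixing fewer than 27 variables.

**An expanding family of tuples.** Put $q=2^{66}(2s)^{10}$, $\nu=64q$ and $n=q^9$. Split the variables into 64 groups of size $q$. Form tuples $e_1,\dots,e_n$, each containing one variable from every group, with all choices uniform and independent.

Given $K\subseteq[n]$ of size $t\le2s$, expose the $64t$ choices for its tuples one at a time. Each choice repeats an earlier one with conditional probability at most $t/q$. So the probability that some $K$ of size $t$ has at least $10t$ repeats is at most
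$$n^t\,2^{64t}(t/q)^{10t}=(2^{64}t^{10}/q)^t\le4^{-t}.$$
Since $\sum_{t\ge1}4^{-t}<1$, we can fix tuples for which this happens for no $t\in[1,2s]$.

Call a variable *shared* in $K$ if it lies in at least two tuples indexed by $K$. A variable that occurs $j\ge2$ times causes $j-1\ge j/2$ repeats. Consequently,
$$\text{if }1\le|K|\le2s,\text{ the shared variables have fewer than }20|K|\text{ occurrences in these tuples.}\tag{3}$$

**Proof of (i).** The $n$ functions $\psi(u_{e_i})$ lie in the span of at most $2^{64}q^8<n$ monomials. Hence there is a relation $\sum_ia_i\psi(u_{e_i})\equiv0$, which we normalize so that $\sum_i|a_i|=2$. Write $a_i=\varepsilon_i\lambda_i$ with $\varepsilon_i=\pm1$ and $\lambda_i\ge0$, and set
$$T_i(u)=\tfrac12\big(1+\varepsilon_i\psi(u_{e_i})\big).$$
Then (i) holds.

**Proof of (ii).** We use the width argument of Ben-Sasson and Wigderson [BW]. For a partial assignment $\rho$, let $\mu(\rho)$ be the least size of a set $K$ such that every completion of $\rho$ has $T_i=1$ for some $i\in K$. By (i), $1\le\mu(\rho)\le n$. Write $|\rho|$ for the number of assigned variables. We claim that
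$$\mu(\rho)\le2s\quad\Longrightarrow\quad|\rho|>7\mu(\rho).\tag{4}$$

Take an optimal $K$ and any $i\in K$. By minimality, some completion of $\rho$ has $T_j=0$ for all $j\in K\setminus\{i\}$. This remains true if we change variables of $e_i$ that are neither shared nor assigned by $\rho$. So $T_i=1$ under all such changes. It follows that at least 27 variables of $e_i$ are shared or assigned. Summing over $i\in K$ and using (3) gives $27|K|<20|K|+|\rho|$, which proves (4).

By (4), the empty assignment has $\mu>2s$. The adversary keeps $\mu>2s$ as follows. If $\rho^+$ and $\rho^-$ are the two extensions of $\rho$ to a queried variable, then $\mu(\rho)\le\mu(\rho^+)+\mu(\rho^-)$. So one extension has $\mu>s$. It assigns at most $s$ variables, so by (4) it has $\mu>2s$. The adversary chooses this extension. At the end $\mu>2s$, which gives (ii). ∎

## 4. A tournament

The next construction is a variant of Pabbaraju's unambiguous DNF [P]. Total functions whose randomized query complexity is far below their certificate complexity were found in [BK, Se]. We need a further property: the seeds on which the algorithm can fail must lie in a small set that depends only on the satisfied term.

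Let $k\ge2$ be a power of two. There are $k$ players. For each pair $\{i,j\}$, the input $v$ contains a *match*: a string of $2k$ cells with values in $\{\bot,i,j\}$. Player $i$ *wins the match at time $\tau$* if the string begins with $\tau-1$ symbols $\bot$ followed by $i$.

A *victory* is a tuple $P=(i,(\tau_j)_{j\ne i})$, where the $\tau_j$ are positive integers with $\sum_j\tau_j\le2k$. The input $v$ *satisfies* $P$ if $i$ wins against each $j\neq i$ at time $\tau_j$.

There are $k\binom{2k}{k-1}\le8^k$ victories. Each depends on at most $2k$ cells, and each input satisfies at most one of them. The input $v^\bot$ in which every cell is $\bot$ satisfies none.

**Lemma 8.** For every set $I$ of at most $k^2/2$ cells, some input satisfies a victory and equals $\bot$ on $I$.

*Proof.* Each cell concerns two players, so some player $i$ has at most $k$ cells of $I$ in its matches. Let $\tau_j$ be the first position of the match $\{i,j\}$ that is not in $I$. Then $\sum_j\tau_j\le k+(k-1)$. Put $i$ in these positions and $\bot$ everywhere else. ∎

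**Lemma 9.** For every $n\ge2$ there are decision trees $A_1,\dots,A_n$ of depth $O(k\log k\log n)$, and for every victory $P$ a set $\operatorname{Bad}(P)\subseteq[n]$ of size less than $k$, such that:

- each $A_a$ outputs either "none" or a victory that the input satisfies;
- if the input satisfies $P$ and $a\notin\operatorname{Bad}(P)$, then $A_a$ outputs $P$.

*Proof.* A *bracket* places the players at the leaves of a complete binary tree. Given a bracket, play a knockout tournament in rounds $t=0,\dots,\log k-1$.

When two players meet in round $t$, read the first $\min(16\cdot2^t,2k)$ cells of their match. If these cells show a winner, the winner advances. Otherwise both players are eliminated. A player with no opponent advances. Round $t$ has at most $k/2^{t+1}$ matches, so it costs at most $8k$ queries.

If a player survives all rounds, read each of its matches up to the first symbol other than $\bot$, giving up after $2k$ cells in total. If this reveals a victory, output it. In all other cases output "none". The total cost is $O(k\log k)$.

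Call a bracket *unsafe* for $P=(i,(\tau_j))$ if, for some $j$ and $t$, the paths of $i$ and $j$ join in round $t$ and $\tau_j>16\cdot2^t$. With a safe bracket, the algorithm outputs $P$ on every input satisfying $P$, whatever the other matches contain. In a uniformly random bracket, the paths of $i$ and $j$ join in round $t$ with probability $2^t/(k-1)$. Therefore
$$\Pr[\text{unsafe}]\le\sum_{j\ne i}\ \sum_{t:\,2^t<\tau_j/16}\frac{2^t}{k-1}\le\sum_{j\ne i}\frac{\tau_j}{8(k-1)}\le\frac12 .$$

We now fix the randomness, as in Newman's argument [Ne]. Let each $A_a$ try its own $\lceil\log n\rceil+4$ independent random brackets and output any victory it finds. Put $a\in\operatorname{Bad}(P)$ if all these brackets are unsafe for $P$. For fixed $P$, these $n$ events are independent, and each has probability at most $1/(16n)$. Hence
$$\Pr\big[|\operatorname{Bad}(P)|\ge k\big]\le n^k(16n)^{-k}=16^{-k}.$$
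There are at most $8^k$ victories, so some choice of brackets works for all of them. ∎

## 5. Proof of Theorem 1

Let $k$ be a large power of two. Apply Proposition 7 with $s=k^5$, and then Lemma 9 with the resulting $n$. Define
$$f(u,v)=1-\sum_P\mathbf 1[v\text{ satisfies }P]\prod_{j\in\operatorname{Bad}(P)}\big(1-T_j(u)\big).\tag{5}$$
At most one summand is nonzero, so $f$ is 0/1-valued on all inputs. It has $N=\Theta(k^{50})$ variables, each with at most three values. Take $\Sigma=\{\pm1\}^2$ and $M=M_f$. Both $\log m$ and $\log n$ are $\Theta(\log k)$.

**The nonnegative rank is small.** For each $i\in[n]$, the following decision tree computes $T_i(u)f(u,v)$.

1. Evaluate $T_i(u)$. If it is 0, output 0.
2. Run $A_i$ on $v$. If it returns "none", output 1.
3. If it returns $P$, output 1 exactly when $T_j(u)=1$ for some $j\in\operatorname{Bad}(P)$.

Only step 2 needs justification. If $v$ satisfies no victory, then $f=1$. If $v$ satisfies a victory $P$ that $A_i$ missed, then $i\in\operatorname{Bad}(P)$. Since $T_i(u)=1$, the product in (5) vanishes, and again $f=1$.

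This tree has depth $O(k\log^2k)$. By Proposition 7(i), $M=\sum_i\lambda_iM_{T_if}$. So (2) gives
$$\operatorname{rk}_+(M)\le n\,(4m)^{O(k\log^2k)}=2^{O(k\log^3k)}.$$
Each summand in (5) depends on at most $66k$ variables. Hence the complementary matrix $M_{1-f}$ has binary rank at most $8^k(4m)^{66k}=2^{O(k\log k)}$.

**The binary rank is large.** Put $d=\frac14k^2\log m-1$, so that $d\le N^{2/3}$ and $w=k^2/2$. Suppose that $\operatorname{rk}_{\mathbb N}(M)\le2^d$. By Theorem 3(b), there is a decision tree of depth $O(k^4\log^2k)\le s$ that outputs a certificate of size at most $k^2/2$ for every input in $f^{-1}(1)$.

Run this tree. Answer every query to $v$ with $\bot$, and answer queries to $u$ using the adversary of Proposition 7(ii). For every $u$ consistent with the answers, the input $(u,v^\bot)$ reaches the same leaf and has $f=1$. So the output $I$ of that leaf has size at most $k^2/2$ and is a certificate for each of these inputs.

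By Lemma 8, some $v$ satisfies a victory $P$ and equals $\bot$ on the cells in $I$. Since $|\operatorname{Bad}(P)|\le s$, some $u$ consistent with the answers has $T_j(u)=0$ for all $j\in\operatorname{Bad}(P)$. Then $f(u,v)=0$, although $(u,v)$ agrees with $(u,v^\bot)$ on $I$. This is a contradiction. Hence
$$\log\operatorname{rk}_{\mathbb N}(M)>d=\Omega(k^2\log k).$$

**Choice of $k$.** Fix a constant $C$ such that both upper bounds are at most $2^{Ck\log^3k}$. Given $r$, take the largest power of two $k$ with $Ck\log^3k\le\log r$. Then $k=\Theta(\log r/(\log\log r)^3)$, and so $k^2\log k=\Theta(\log^2r/(\log\log r)^5)$. ∎

## 6. Lifts of affine semigroups

We recall the setting of [GW1]. Let $\Gamma$ be an affine semigroup that is *positive*, meaning that its cone is pointed. Its dual is $\Gamma^*=\operatorname{Hom}(\Gamma,\mathbb Z_+)$. Its *slack matrix* $S_\Gamma$ pairs the minimal generators of $\Gamma$ with those of $\Gamma^*$.

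A *lift* is a homomorphism $\iota:\Gamma\to\widetilde\Gamma$ into a positive affine semigroup such that $\iota^*(\widetilde\Gamma^*)=\Gamma^*$. Its *size* is the number of minimal generators of $\widetilde\Gamma$. The main theorem of [GW1] states that the least size of a lift equals $\operatorname{rk}_{\mathbb N}(S_\Gamma)$.

**Lemma 10.** If $\operatorname{rk}_{\mathbb N}(M)=r$, then the set $\{(x,y):M(x,y)\ge2\}$ is a union of at most $2r^2$ rectangles.

*Proof.* Write $M(x,y)=\sum_{t=1}^r u_t(x)v_t(y)$ over $\mathbb Z_+$. The sum is at least 2 exactly when two terms are positive, or some term has one factor at least 2 and the other at least 1. These conditions define $\binom r2+2r\le 2r^2$ rectangles. ∎

### Proof of Theorem 2

**The matrix.** Let $q$ be a large power of two. Consider $q$ flocks of $q$ pigeons each, and $2q$ holes. The variables are:

- a bit $c_j$ for each flock $j$, which says whether its pigeons are *active*;
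- for each pigeon, a pointer to a hole;
- for each hole, a pointer to a pigeon.

Thus $N=q^2+3q$, and we may take $|\Sigma|=q^2$.

An active pigeon and a hole are *matched* if they point to each other. Let $U$ be the number of unmatched active pigeons, and let $E$ be the number of unmatched holes. Counting matched pairs gives $q\sum_jc_j-U=2q-E$. Define
$$g=2-\sum_jc_j+U=\frac{E+(q-1)U}{q}.$$
The first expression shows that $g$ is integer-valued. The second shows that it is nonnegative.

Together, $E$ and $U$ are sums of $q^2+2q$ indicator functions, each of decision-tree depth at most 3. Put $n=(q^2+2q)(mq^2)^3=q^{O(1)}$. By (2), there are vectors $a_x,b_y\in\mathbb Z_+^n$ with
$$q\,M_g(x,y)=\langle a_x,b_y\rangle.\tag{6}$$

Let $f=\mathbf 1[g\ge2]$. Take any input with all $c_j=0$, so that $g=2$. A set $I$ of fewer than $q$ variables misses all the variables of some flock, and it misses the pointers of at least $q$ holes. Activate that flock and match it into these holes. This leaves the variables in $I$ unchanged and gives $g=1$. So the input has no certificate of size less than $q$.

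Apply Theorem 3(a) with $d=\frac14q\log m-1\le N^{2/3}$, for which $w=q/2$. Together with Lemma 10, it gives $2\operatorname{rk}_{\mathbb N}(M_g)^2>2^d$. In particular, $\operatorname{rk}_{\mathbb N}(M_g)\ge2^q$.

**The semigroup.** Let $\Lambda\subseteq\mathbb Z^n$ be the lattice generated by $q\mathbb Z^n$ and the vectors $a_x$. Put $\Gamma=\Lambda\cap\mathbb R^n_+$. This is a normal affine semigroup with lattice $\Lambda$ and cone $\mathbb R_+^n$. Its dual is $\Gamma^*=\Lambda^*\cap\mathbb R_+^n$.

Since $q\mathbb Z_+^n\subseteq\Gamma$, the minimal generators of $\Gamma$ lie in $[0,q]^n$. Since $\mathbb Z^n_+\subseteq\Gamma^*$, those of $\Gamma^*$ lie in $[0,1]^n$. Both sets of generators are nonnegative and span $\mathbb R^n$. Thus $S_\Gamma$ has entries at most $qn\le n^2$, and its rank and nonnegative rank both equal $n$.

We have $a_x\in\Gamma$. By (6) and the integrality of $M_g$, we also have $b_y/q\in\Gamma^*$. Writing these vectors in terms of the minimal generators gives $M_g=DS_\Gamma D'$ for nonnegative integer matrices $D$ and $D'$. Hence
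$$\operatorname{rk}_{\mathbb N}(S_\Gamma)\ge\operatorname{rk}_{\mathbb N}(M_g)\ge2^q=2^{n^{\Omega(1)}}.$$
The theorem of Gouveia and Wiebe completes the proof. ∎

### The Fibonacci semigroups

Gouveia and Wiebe ask whether their $n$-th Fibonacci slack matrix $S_n$ always has $\operatorname{rk}_{\mathbb N}(S_n)=n+2$. It does not: their logarithmic lower bound is sharp up to a constant factor. The proof uses the folding method known for regular polygons [FRT].

Let $G_t$ be the matrix with entries $F_{|a-b|}$, where $a$ is even, $b$ is odd, and both lie in $[0,2^t]$. For $t\ge2$, put $\alpha=|a-2^{t-1}|$ and $\beta=|b-2^{t-1}|$. Then $\alpha$ is even and $\beta$ is odd.

If $a$ and $b$ lie on opposite sides of $2^{t-1}$, the entry is
$$F_{\alpha+\beta}=F_{|\alpha-\beta|}+F_\alpha L_\beta,$$
where $L_\beta$ is the Lucas number. Otherwise the entry is $F_{|\alpha-\beta|}$. So $G_t$ is obtained from $G_{t-1}$ by repeating rows and columns and adding two products of nonnegative integer vectors. Hence $\operatorname{rk}_{\mathbb N}(G_t)\le2t$.

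Apart from its first two rows, $S_n$ is a submatrix of $G_t^\top$ whenever $2^t\ge2n+2$. Combined with the lower bound in [GW1], this gives $\operatorname{rk}_{\mathbb N}(S_n)=\Theta(\log n)$.
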